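\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\val}{val}

\title{Progressions of every length in arbitrary finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $k\geq3$ we transfer upper bounds for $k$-progression-free sets
from intervals to arbitrary finite groups, with a polynomial loss in the
logarithm of the order. Together with the recent bound of OpenAI for
intervals, this gives
\[
 r_k(G)\leq C|G|\exp\bigl(-c(\log|G|)^\alpha\bigr)
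\]
for every finite group $G$, where $C,c,\alpha>0$ depend only on $k$.
Such a bound was known only for $k=3$. The main step is an estimate for
$\F_p^n$ which is uniform in $p$ and uses no bound for intervals.
\end{abstract}

\maketitle

\section{Introduction}

Write $r_k(N)$ for the maximum size of a subset of $\{1,\ldots,N\}$ with no
nonconstant arithmetic progression of length $k$. Szemer\'edi \cite{Sze75}
proved that $r_k(N)=o(N)$, and Gowers \cite{Gow01} gave the first bound of
reasonable shape for all $k$. This was improved to
$r_4(N)\ll N(\log N)^{-c}$ by Green and Tao \cite{GT17}, and to
$r_k(N)\ll_k N\exp(-(\log\log N)^{c_k})$ by Leng, Sah and Sawhney
\cite{LSS24b}. In view of Behrend's construction \cite{Beh46}, the best
shape one can hope for is
\begin{equation}\label{eq:interval}
 r_k(N)\ll_k N\exp\bigl(-c(\log N)^\alpha\bigr),\qquad c,\alpha>0.
\end{equation}
Kelley and Meka \cite{KM23} proved \eqref{eq:interval} for $k=3$. For general
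$k$ it is the main theorem of a recent preprint of OpenAI \cite{OAI26}.

Bounds for intervals say nothing about groups of small exponent.
For $k=3$ the space $\F_p^n$ is handled by the polynomial method of Ellenberg
and Gijswijt \cite{EG17}. For $k=4$ and fixed $p\geq5$, Green and Tao
\cite{GT12} showed that the density is $O(n^{-c})$. We know of no earlier
bound of the form $\exp(-n^\alpha)$ for any $4\leq k\leq p$.

Now let $G$ be a finite group. A set $X\subseteq G$ is
\emph{$k$-progression-free} if it does not contain
$x,xy,\ldots,xy^{k-1}$ for any $x\in G$ and $y\neq1$. Let $r_k(G)$ be the
largest size of such a set, and put $\rho_k(G)=r_k(G)/|G|$ and
$\rho_k(N)=r_k(N)/N$. Sanders \cite{San17} bounded $\rho_3(G)$ by passing to
a large abelian subgroup. Sabatini \cite{Sab26} conjectured that intervals are
the hardest case, in the sense that
\begin{equation}\label{eq:conj}
 \rho_k(G)\ll_k\rho_k(|G|)^{\theta_k}\qquad\text{for some }\theta_k>0.
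\end{equation}
In his terminology, a class of finite groups satisfies
$(\mathrm{AP}_{k,\alpha})$ if $\rho_k(G)\ll\exp(-c(\log|G|)^\alpha)$
throughout the class, for some $c>0$. Using \cite{EG17} and \cite{Rag26}, he
proved $(\mathrm{AP}_{3,\alpha})$ for all finite groups and all $\alpha<1/6$.
For $k\geq4$ his results assume a bound for abelian or nilpotent groups,
and the passage from intervals to abelian groups is left open.

Our main result makes this passage for every $k$.

\begin{theorem}[From intervals to arbitrary groups]\label{thm:main}
For every $k\geq3$ there is $\gamma>0$ with the following property.
Let $G$ be a finite group and let
$N=\lceil\exp((\log|G|)^\gamma)\rceil$. Then
\[ \rho_k(G)\ll_k\rho_k(N). \]
If $G$ has no element of order at least $N$, then $\rho_k(G)\ll_k1/N$.
\end{theorem}

\begin{corollary}\label{cor:main}
Fix $k\geq3$. If \eqref{eq:interval} holds, then the class of all finite
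groups satisfies $(\mathrm{AP}_{k,\alpha'})$ for some $\alpha'>0$.
By \cite{OAI26}, this is the case for every $k$.
\end{corollary}

Theorem~\ref{thm:main} does not depend on \cite{OAI26}. With \cite{GT17} and
\cite{LSS24b} instead, it gives $\rho_4(G)\ll(\log|G|)^{-c}$ and
$\rho_k(G)\ll_k\exp(-(\log\log|G|)^{c_k})$ for all finite groups. We do not
prove \eqref{eq:conj}: our transfer preserves the shape of
\eqref{eq:interval}, but not the exponent $\alpha$.

The obstacle is the group $\F_p^n$. A bound for each fixed prime is not
enough, because the known bounds for intervals give nothing of the required
strength when $\log p=n^{o(1)}$, and in this range $p$ can be larger than any
power of $n$. We need the following uniform estimate.

\begin{theorem}[Vector spaces of any characteristic]\label{thm:vector}
For every $k\geq3$ there are $c,\alpha>0$ such that, for all primes $p$ and all
$n\geq1$,
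\[ \rho_k(\F_p^n)\leq p\exp(-cn^\alpha). \]
\end{theorem}

The proof requires an inverse theorem for the Gowers norms with the same
uniformity. Write $e(x)=\exp(2\pi ix/p)$ for $x\in\F_p$.

\begin{theorem}[Uniform inverse theorem]\label{thm:inverse}
For every $j\geq1$ there is $C$ such that the following holds for all primes
$p\geq j+2$. If $f\colon\F_p^n\to\mathbb C$ satisfies $|f|\leq1$ and
$\|f\|_{U^{j+1}}\geq\delta$, then there is a polynomial $R$ of degree at most
$j$ with
\[ |\E_xf(x)e(-R(x))|\geq\exp\bigl(-(\log(p/\delta))^C\bigr). \]
\end{theorem}

For a fixed prime this is a recent theorem of Mili\'cevi\'c \cite{Mil26}.
We give a different proof, in which the dependence on $p$ is under control.
It treats approximate polynomials in the rank metric, a problem considered by
Kazhdan and Ziegler \cite{KZ18}, and its main step is modelled on the
sunflower arguments of \cite{GTZ12,LSS24a}.

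The plan of the proof of Theorem~\ref{thm:vector} comes from \cite{OAI26}.
From there we take the comparison of shifted products, the sampling through
layers of increasing degree, the return of a density increment from the
sample, and the triangular dependence of the parameters. No statement of
\cite{OAI26} is used in the proof. We replace the density iteration by the
choice of one extremal variety, and a single proposition serves both for the
comparison and for the return.

\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}
\hline
 & $k=3$ & $k\geq4$\\ \hline
Intervals & \cite{KM23,Rag26} & \cite{OAI26}\\ \hline
Vector spaces & \cite{EG17} & Theorem~\ref{thm:vector}\\ \hline
Arbitrary groups & \cite{Sab26} & Corollary~\ref{cor:main}\\ \hline
\end{tabular}
\vspace{0.2cm}
\caption{Bounds of the shape \eqref{eq:interval} or better.}
\end{table}

Section~\ref{sec:prelim} collects the results that we quote, and
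Section~\ref{sec:inverse} proves Theorem~\ref{thm:inverse}.
Section~\ref{sec:global} shows how to replace locally defined polynomials by
global ones. We count progressions in Section~\ref{sec:count}, prove
Theorem~\ref{thm:vector} in Section~\ref{sec:vector}, and return to groups in
Section~\ref{sec:groups}.

\medskip\noindent
{\bfseries Notation.} Logarithms are natural, and $[r]=\{1,\ldots,r\}$.
We write $\E_Zf$ for the average of $f$ on $Z$. A function is
\emph{bounded} if its absolute value is at most $1$. From now on, implied
constants may depend on $k$, but never on $p$ or on a dimension.

\section{Preliminaries}\label{sec:prelim}

\subsection{Subgroups}

The first fact follows by averaging over left cosets; see
\cite[Lemma~2.1]{Sab26}.

\begin{lemma}\label{lem:coset}
If $H\leqslant G$, then $\rho_k(G)\leq\rho_k(H)$.
\end{lemma}

\begin{theorem}[Pyber \cite{Pyb97}]\label{thm:pyber}
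Every finite group $G$ has an abelian subgroup $A$ with
$\log|A|\gg\sqrt{\log|G|}$.
\end{theorem}

\subsection{Conventions}

Until the end of Section~\ref{sec:vector} we fix $k\geq3$, put $s=k-2$, and
let $p\geq k$ be prime. Vector spaces are finite-dimensional over $\F_p$.

Let $L\geq\max(2,\log p)$ be a parameter. A quantity is \emph{small} if it is
at most $L^{O(1)}$, and \emph{noticeable} if its absolute value is at least
$\exp(-L^{O(1)})$. A subset of a probability space is \emph{dense} if its
measure is noticeable, and a \emph{small sum} has a small number of terms.
A statement in this language means that, for every $L$, hypotheses with bounds
$L$ and $e^{-L}$ give conclusions with bounds $L^{O(1)}$ and
$\exp(-L^{O(1)})$. We only compose a bounded number of such statements.
If every member of a dense set carries one of $\exp(L^{O(1)})$ labels, for
instance a small number of scalars, then the label is constant on a dense
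subset. We call this \emph{pigeonholing}.

Put $\partial_hv(x)=v(x+h)-v(x)$ and $\Delta_hf(x)=f(x+h)\overline{f(x)}$.
For a tuple $h$, these symbols denote iterated derivatives.
Thus $\|f\|_{U^j}^{2^j}=\E_{x\in V,\,h\in V^j}\Delta_hf(x)$.
If $H_1,\ldots,H_r\leqslant V$ and $b_t$ is a bounded $H_t$-invariant function
for each $t$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
 \Bigl|\E_xF(x)\prod_tb_t(x)\Bigr|^{2^r}
 \leq\E_x\,\E_{h_1\in H_1,\ldots,h_r\in H_r}\Delta_hF(x).
\end{equation}
We also use \emph{box counting}: if $A\subseteq V^r$ has density $\delta$, then
for a proportion at least $\delta^{2^r}$ of the pairs $x,x'\in V^r$ we have
$\prod_t\{x_t,x_t'\}\subseteq A$.

If $P$ is a polynomial map of degree at most $j$, then
$\partial^jP(h_1,\ldots,h_j):=\partial_hP$ is multilinear. The \emph{bias} of a
multilinear form $T$ is $\E\,e(T)$, and \eqref{eq:CS} gives
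$|\E\,e(P)|^{2^j}\leq\bias(\partial^jP)$ for scalar $P$.

A \emph{system of type} $(d_1,\ldots,d_m)$, where $1\leq d_a\leq s$, is a tuple
$S$ of polynomials with $\deg S_a\leq d_a$. The type is part of the data, and
$m$ is the \emph{length}. We write $Z(S)$ for the common zero set.

\subsection{Four tools}

\begin{theorem}[Warning \cite{War35}]\label{thm:warning}
If polynomials over $\F_p$ whose degrees sum to $D$ have a common zero, then
their common zero set has density at least $p^{-D}$.
\end{theorem}

A multilinear form has \emph{low rank} if it is a small sum of products of two
multilinear forms in complementary nonempty sets of variables. For a form in
one variable, this means that it is zero.

\begin{theorem}[Mili\'cevi\'c \cite{Mil19}; see also Janzer \cite{Jan20}]
\label{thm:rank}
A multilinear form in $O(1)$ variables with noticeable bias has low rank.
\end{theorem}

The constants in \cite{Mil19} depend only on the number of variables.
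We note two consequences. If a multilinear map $T\colon V^D\to W$ vanishes on
a dense set, then the form $z\cdot T(h)$ on $V^D\times W^*$ has noticeable
bias. Hence $T$ is a small sum of terms
\begin{equation}\label{eq:scalar}
 \beta(h_K)\,T'(h_{K^c}),\qquad\emptyset\neq K\subseteq[D],
\end{equation}
with $\beta$ a scalar multilinear form. Next, let $\deg P\leq j\leq s$. Then
$P(x)-\partial^jP(x,\ldots,x)/j!$ has degree less than $j$. So if
$\partial^jP$ has noticeable bias, then $P$ is a small sum
\begin{equation}\label{eq:polyrank}
 P=P_0+\sum_bA_bB_b,\qquad
 \deg P_0,\deg A_b,\deg B_b<j,\quad\deg A_b+\deg B_b\leq j.
\end{equation}

\begin{theorem}[Sanders \cite{San12}]\label{thm:freiman}
Let $\xi$ map a subset of $V$ to $W$. Suppose that
$\xi(h_1)+\xi(h_2)=\xi(h_3)+\xi(h_4)$ for a dense set of the solutions of
$h_1+h_2=h_3+h_4$ in $V$. Then $\xi$ agrees with an affine map on a dense
subset of $V$.
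\end{theorem}

\begin{proof}
We check the dependence on $p$. By the Balog--Szemer\'edi--Gowers theorem
\cite{TV06}, the graph of $\xi$ has a subset $\Gamma$ with $|\Gamma|/|V|$ and
$|\Gamma|/|\Gamma+\Gamma|$ noticeable. By \cite[Theorem~1.1]{San12},
$2\Gamma-2\Gamma$ contains a coset progression $H+P$ of small rank $r$ with
$|H+P|/|\Gamma|$ noticeable. Since $|P|\leq p^r$, the ratio $|H|/|V|$ is
noticeable. By Pl\"unnecke's inequality, $|H|\leq\exp(L^{O(1)})|V|$ and some
coset of $H$ contains a noticeable part of $\Gamma$. This coset has a dense
projection to $V$, so it is covered by $\exp(L^{O(1)})$ graphs of affine maps.
\end{proof}

A set of density $\beta$ in an affine space is \emph{$(\eps,q)$-spread} if it
has density at most $(1+\eps)\beta$ on every affine subspace of codimension at
most $q$. Put $\mu_B=\beta^{-1}1_B$.

\begin{theorem}[Kelley--Meka \cite{KM23}]\label{thm:KM}
For every $\eps>0$ there are $\eps_1\in(0,1)$ and $C$ such that the following
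holds. If $B_1,B_2\subseteq V$ have density at least $e^{-L}$ and are
$(\eps_1,L^C)$-spread, then $\|\mu_{B_1}*\mu_{B_2}-1\|_r\leq\eps$ for all even
$r\leq L$.
\end{theorem}

Indeed, Cauchy--Schwarz on the Fourier side bounds the square of this norm by
$\prod_i\|\mu_{B_i}\circ\mu_{B_i}-1\|_r$, where $\circ$ is the difference
convolution. If one factor exceeds $\eps$, then Steps 2--5 of
\cite[\S\S1--3]{BS23} give a density increment, with constants independent
of the characteristic.

\section{The inverse theorem}\label{sec:inverse}

For $x=(x_0,\ldots,x_d)\in V^{d+1}$ put $\Sigma x=x_0+\cdots+x_d$.
A vector-valued function of $x$ is \emph{cylindrical} if it is a sum of $d+1$
functions, the $l$th of which is independent of $x_l$. Polynomial maps of
degree at most $d$ are cylindrical. We write $F\sim F'$ on $\G$ if both are
defined on $\G$ and $F-F'$ agrees there with a cylindrical function.
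Throughout this section $0\leq d\leq s-1$.

\subsection{Integration}

Let $\iota_lh\in V^{d+1}$ have $h$ in place $l$ and zeros elsewhere. If $T$ is
a $D$-linear map on $V^{d+1}$ and $\pi\colon[D]\to\{0,\ldots,d\}$, put
\[ T^\pi(h_1,\ldots,h_D)=T(\iota_{\pi(1)}h_1,\ldots,\iota_{\pi(D)}h_D). \]
The next lemma is a form of the symmetry argument of \cite{GT08}.

\begin{lemma}\label{lem:symmetry}
Let $Q\colon V^{d+1}\to\F_p$ have degree at most $D$, and let $T=\partial^DQ$.
Let $f,b_0,\ldots,b_d$ be bounded, with $b_l$ independent of $x_l$. If
$\pi,\pi'$ are surjective, then
\[
 \Bigl|\E_xf(\Sigma x)e(Q(x))\prod_lb_l(x)\Bigr|^{2^{D+1}}
 \leq\bias(T^\pi-T^{\pi'}).
\]
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, the squared modulus of the average is at most the average
of $e(Q(x)-Q(x'))\prod_lb_l(x)\overline{b_l(x')}$ over the space of pairs with
$\Sigma x=\Sigma x'$. Apply \eqref{eq:CS} on this space with
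$H_t=\{(\iota_{\pi(t)}h,\iota_{\pi'(t)}h):h\in V\}$, for $t\in[D]$.
By surjectivity, each of $b_l(x)$ and $b_l(x')$ is invariant under some $H_t$.
\end{proof}

\begin{lemma}\label{lem:separate}
Let $D=O(1)$. For each $I\subseteq[D]$ let $T_I\colon V^D\to U\otimes W$ be a
small sum of products $A(h_I)\otimes B(h_{I^c})$ of multilinear maps.
Suppose that $\sum_IT_I$ vanishes on a dense set. Then each $T_I$ is a small
sum of multilinear terms $\beta(h_K)A(h_{I\setminus K})\otimes
B(h_{I^c\setminus K})$ with $K\neq\emptyset$ and $\beta$ scalar.
\end{lemma}

\begin{proof}
Regard all maps as forms in $(h,u,w)$, where $u\in U^*$ and $w\in W^*$.
Fix $I$, and write $T_I=\sum_aA_a(h_I,u)B_a(h_{I^c},w)$. By \eqref{eq:scalar},
$T_I$ is also a small sum of products, each with a distinguished factor which
is a form either in $(h_J,u)$ with $J\neq I$, or in $h_K$ with
$K\neq\emptyset$. Consider the distinguished factors whose variables lie
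among $(h_I,u)$, and let $Y$ be the set of $(h_I,u)$ where they all vanish.
Each of them omits one of these variables, and $Y$ is dense by
Theorem~\ref{thm:warning}.

Every other distinguished factor involves some $h_t$ with $t\notin I$, and does
not involve $w$. So for each $(h_I,u)\in Y$, the form $\sum_aA_a(h_I,u)B_a$ in
$(h_{I^c},w)$ has low rank. Among the vectors $(A_a(h_I,u))_a$ with
$(h_I,u)\in Y$, choose a basis of their span. Change coordinates in the $A_a$,
and dually in the $B_a$, so that this basis consists of the first $m$ standard
vectors. Then $B_a$ has low rank for $a\leq m$. For $a>m$ the form $A_a$
vanishes on $Y$, so $\E\,1_Ye(A_a)$ is noticeable. By \eqref{eq:CS} and
Theorem~\ref{thm:rank}, $A_a$ has low rank. Finally, each product in such a
low-rank decomposition has a factor involving neither $u$ nor $w$.
\end{proof}

\begin{proposition}\label{prop:integrate}
Let $v$ map a subset of $V$ to $U\otimes W$, and suppose that
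$v(\Sigma x)\sim Q(x)$ on a dense set. Here $Q$ is a small sum of products
$\theta\otimes\theta'$ of polynomial maps on $V^{d+1}$, with
$\deg\theta,\deg\theta'\leq s$ and $\deg\theta+\deg\theta'\leq D$.
Then there is a polynomial map $E\colon V\to U\otimes W$ of degree at most $D$,
whose values have small rank, such that $(v-E)(\Sigma x)\sim0$ on a dense
subset.
\end{proposition}

\begin{proof}
We use induction on $D\leq2s$, the case $D\leq d$ being trivial. We may assume
that all $\theta,\theta'$ are homogeneous. By the Leibniz rule,
$T:=\partial^DQ=\sum_{I\subseteq[D]}T_I$, where
\[
 T_I(y_1,\ldots,y_D)=\sum\partial^{|I|}\theta(y_I)\otimes
 \partial^{D-|I|}\theta'(y_{I^c}),
\]
summed over the products of bidegree $(|I|,D-|I|)$.

For $z\in(U\otimes W)^*$, apply Lemma~\ref{lem:symmetry} to $z\cdot Q$, with
$f=e(-z\cdot v)$ on the domain of $v$ and $f=0$ elsewhere, and with the $b_l$
coming from the cylindrical function. Averaging over $z$, we find that
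$T^\pi-T^{\pi'}$ vanishes on a dense set whenever $\pi,\pi'$ are surjective.
So Lemma~\ref{lem:separate} applies to the maps $T_I^\pi-T_I^{\pi'}$.

Fix a surjection $\pi_0$. Let $j$ range over the integers with
$0\leq j,D-j\leq s$, and put $c_j=1/(j!\,(D-j)!)$ and
$E_D(y)=\sum_jc_jT_{[j]}^{\pi_0}(y,\ldots,y)$. The values of $E_D$ have small
rank. The products of total degree $D$ in $Q$ sum to
$\sum_jc_jT_{[j]}(x,\ldots,x)$, and this differs from $E_D(\Sigma x)$ by
\[
 \sum_jc_j\sum_\pi\bigl(T_{[j]}^\pi-T_{[j]}^{\pi_0}\bigr)
 (x_{\pi(1)},\ldots,x_{\pi(D)}).
\]
The terms with $\pi$ not surjective are cylindrical. The others are small sums
of terms with a scalar factor $\beta$, as in Lemma~\ref{lem:separate}.
After pigeonholing the values of all these factors, $v-E_D$ satisfies the
hypothesis with $D-1$ in place of $D$.
\end{proof}

\subsection{Approximate polynomials}

We prove three statements together, for all vector spaces $V,U,W$.
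A map on a subset of $V^{d+1}$ is \emph{separately affine} if, whenever all
variables but one are fixed, it is the restriction of an affine map.

\begin{itemize}
\item[$\mathrm P(d)$:] Let $v$ map a subset of $V$ to $W$. If
$v(\Sigma x)\sim0$ on a dense subset of $V^{d+1}$, then $v$ agrees on a dense
set with a polynomial map of degree at most $d$.
\item[$\mathrm R(d)$:] Let $\Phi$ map a subset of $V$ to $U\otimes W$. If
$\partial_h\Phi(y)$ is defined and has small rank for a dense set of
$(y,h)\in V\times V^{d+1}$, then there is a polynomial map $\Psi$ of degree at
most $d$ such that $\Phi-\Psi$ is defined and has small rank on a dense set.
\item[$\mathrm M(d)$:] If $\xi$ is a separately affine map from a dense subset
of $V^{d+1}$ to $W$, then $\xi\sim T$ on a dense set for some multilinear $T$.
\end{itemize}

A \emph{cube} $c=(y,h)\in V\times V^{d+1}$ has \emph{edge vector} $h$ and
vertices $c_\omega=y+\omega\cdot h$, for $\omega\in\{0,1\}^{d+1}$. For a set
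$\Theta$ of maps on $V$, let $\Theta(c)$ be the span of the vectors
$\theta(c_\omega)$ over all $\theta\in\Theta$ and all $\omega$.
The key step is the following.

\begin{lemma}\label{lem:petals}
Assume $\mathrm P(d)$. Let $\Phi_\omega\colon V\to U\otimes W$, and suppose
that $\Xi(c):=\sum_\omega\Phi_\omega(c_\omega)$ has small rank for all $c$ in a
dense set $\G$ of cubes. Then there are a dense set $\G'\subseteq\G$, a small
set $\Theta$ of polynomial maps $V\to U$ of degree at most $d$, maps
$E_\omega\colon V\to U\otimes W$ and vectors $h^\omega\in V^{d+1}$ such that
every $c\in\G'$ satisfies:
\begin{enumerate}
\item[(i)] $\Xi(c)-\sum_\omega E_\omega(c_\omega)\in\Theta(c)\otimes W$;
\item[(ii)] for each $\omega$, the cube $\tilde c$ with edge vector $h^\omega$
and $\tilde c_\omega=c_\omega$ lies in $\G$, and $E_\omega(c_\omega)$ is
obtained from $\Xi(\tilde c)$ by applying a linear map to the factor $U$.
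\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta$ be the density of $\G$, and let $\eta=(\delta/2)^C$ for a large
constant $C$. An \emph{$(\omega,l)$-prism at $y$} is a pair of cubes $(c,c')$
with $c_\omega=c'_\omega=y$ whose edge vectors agree outside place $l$.

\emph{Step 1: a subspace at each point.}
For $M\in U\otimes W$ and $\lambda\in W^*$, let $M\lambda\in U$ be the
contraction. If $M$ has rank $r$ and $\lambda_1,\ldots,\lambda_t$ are random,
then $M\in\langle M\lambda_1,\ldots,M\lambda_t\rangle\otimes W$ except with
probability at most $p^{r-t}$. In this case we say that $M$ is
\emph{detected}. With $t$ small, we can choose the $\lambda_i$ so that $\Xi(c)$
is detected on a set $\G_0$ containing half of $\G$, and so that, for each
$(\omega,l)$, the prisms with $c,c'\in\G$ and $\Xi(c)-\Xi(c')$ undetected form
a proportion at most $\eta$ of all $(\omega,l)$-prisms. Let $S(y)$ be the span
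of the vectors $\Phi_\omega(y)\lambda_i$, over all $\omega$ and $i$.
Its dimension is at most $m:=2^{d+1}t$. For $c\in\G_0$ we can write
\[
 \Xi(c)=\sum_\omega\sigma_\omega(c),\qquad
 \sigma_\omega(c)\in S(c_\omega)\otimes W,
\]
where each $\sigma_\omega(c)$ is obtained from $\Xi(c)$ by a linear map on $U$.

\emph{Step 2: the term $\sigma_\omega(c)$ essentially depends only on
$c_\omega$.} For an $(\omega,l)$-prism at $y$, put
\[ N(c,c')=\sum_{\omega'\neq\omega}\bigl(S(c_{\omega'})+S(c'_{\omega'})\bigr). \]
The term $\Phi_\omega(y)$ cancels in $\Xi(c)-\Xi(c')$. So if this difference is
detected, it lies in $N(c,c')\otimes W$. If also $c,c'\in\G_0$, it follows that
\[
 \sigma_\omega(c)-\sigma_\omega(c')\in\bigl(S(y)\cap N(c,c')\bigr)\otimes W.
\]
Call $b\in S(y)$ \emph{popular at $y$} if, for some $(\omega,l)$, it lies in
$N(c,c')$ for a proportion at least $\eta p^{-m}$ of the $(\omega,l)$-prisms at
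$y$. Let $S_0(y)$ be the span of the popular vectors. Outside a proportion
$2\eta$ of the $(\omega,l)$-prisms, $c,c'\in\G_0$ implies
$\sigma_\omega(c)\equiv\sigma_\omega(c')$ modulo $S_0(y)\otimes W$.

We now shrink $\G_0$ once for each $\omega$. Describe a cube by its
$\omega$-vertex $y$ and its edge vector, and let $\delta'$ be the density of
the current set. By box counting, for a proportion at least
$\delta'^{\,2^{d+1}}$ of the triples $(y,h,h')$, all cubes at $y$ with edge
vector in $\prod_l\{h_l,h_l'\}$ lie in the current set. Passing from $h$ to
$h'$ one place at a time gives $d+1$ uniformly distributed prisms. If $C$ is
large, at least half of these triples involve no exceptional prism. Fix a value
$h'=h^\omega$ for which this half is at least as dense as on average, keep the
corresponding cubes $(y,h)$, and put $E_\omega(y)=\sigma_\omega(\tilde c)$,
where $\tilde c$ is the cube $(y,h^\omega)$. At the end we have a set of cubes
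of density $(\delta/2)^{O(1)}$, with an exponent independent of $C$, on which
(ii) holds and
\begin{equation}\label{eq:S0}
 \Xi(c)-\sum_\omega E_\omega(c_\omega)\in\sum_\omega S_0(c_\omega)\otimes W.
\end{equation}

\emph{Step 3: popular vectors are polynomial.}
Suppose that $b(y)$ is popular at $y$ for all $y$ in a set of density at least
$\eta$. We claim that $b$ agrees on a dense subset with a polynomial map of
degree at most $d$. By pigeonholing and symmetry, take $(\omega,l)=(0,0)$.
A prism is then given by $(y,h_0,h_0',h_1,\ldots,h_d)$. For a dense set of
prisms we have $b(y)=\sum_\nu b_\nu$, where $\nu$ indexes the other vertices
$y_\nu$ and $b_\nu\in S(y_\nu)$. Choose $F_\nu(y')\in S(y')$ independently at
random, for all $\nu$ and $y'$. All the equalities $b_\nu=F_\nu(y_\nu)$ hold
with probability at least $p^{-O(m)}$. So for some choice,
$b(y)=\sum_\nu F_\nu(y_\nu)$ on a dense set of prisms. Substitute
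\[ y=\Sigma x,\qquad h_l=a_l-x_l,\qquad h_0'=a_0'-x_0, \]
and fix the $a_l$ and $a_0'$ by averaging. Each $y_\nu$ is independent of some
$x_l$. Thus $b(\Sigma x)\sim0$ on a dense set, and $\mathrm P(d)$ proves the
claim.

There are at most $p^m|V|$ pairs $(y,b)$ with $b$ popular at $y$. Applying the
claim repeatedly to pairs not yet covered, we obtain a list of
$\exp(L^{O(1)})$ polynomial maps such that, outside a proportion $\eta$ of the
points $y$, every popular vector is $\theta(y)$ for some $\theta$ in the list.
For such $y$, the space $S_0(y)$ is spanned by at most $m$ of these values.
Discard the cubes with an exceptional vertex, and pigeonhole the members of the
list used at the vertices. Then \eqref{eq:S0} gives (i).
\end{proof}

\begin{proposition}\label{prop:three}
The statements $\mathrm P(d)$, $\mathrm R(d)$ and $\mathrm M(d)$ hold for
$0\leq d\leq s-1$.
\end{proposition}

\begin{proof}
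The statement $\mathrm P(0)$ is trivial. Assume $\mathrm P(d)$.

\emph{Proof of $\mathrm R(d)$.} Extend $\Phi$ by zero, and let $\G$ be the set
of cubes in the hypothesis. Apply Lemma~\ref{lem:petals} with
$\Phi_\omega=(-1)^{d+1-|\omega|}\Phi$, obtaining $\G'$, $\Theta$ and
$E_\omega$. By (ii), $\Xi_1(c)=\Xi(c)-\sum_\omega E_\omega(c_\omega)$ has small
rank on $\G'$. Apply the lemma again to $\Xi_1$ and $\G'$, with $U$ and $W$
exchanged, obtaining $\G''$, $\Theta'$ and $E'_\omega$. For $c\in\G''$,
property (ii) shows that $E'_\omega(c_\omega)\in\Theta(\tilde c)\otimes W$,
where the vertices of $\tilde c$ are fixed translates of $c_\omega$. So after
adding boundedly many translates of its members to $\Theta$, we have
\[
 \Xi_1(c)-\sum_\omega E'_\omega(c_\omega)\in\Theta(c)\otimes\Theta'(c)
 \qquad(c\in\G'').
\]
Pigeonhole the coefficients of this tensor, and then fix the base vertex $y$.
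Let $v=\Phi-E_\omega-E_\omega'$ for $\omega=(1,\ldots,1)$, restricted to the
$\omega$-vertices of cubes in $\G''$. On a dense set of $h$ we have
$v(y+\Sigma h)\sim Q(h)$, where $Q$ is a small sum of products of two
polynomial maps of degree at most $d$. Proposition~\ref{prop:integrate} and
$\mathrm P(d)$ now give $\mathrm R(d)$, since all the corrections have small
rank.

\emph{Proof of $\mathrm M(d)$.} Write $\xi(h,y)=\Phi(h)y+\kappa(h)$, with
$h\in V^d$, $y\in V$ and $\Phi(h)\in V^*\otimes W$. We may assume that every
nonempty fibre over $h$ is dense. By box counting in each of the $d$ variables
in turn, for a dense set of choices of $y$ and of $(d+1)$-dimensional cubes
$c^1,\ldots,c^d$ in $V$, the domain contains all the points
$(c^1_{\omega_1},\ldots,c^d_{\omega_d},y)$. On these points $\xi$ is affine in
each $\omega_i$. Its restriction to $\omega_1=\cdots=\omega_d$ therefore has
degree at most $d$, and so has alternating sum zero. Hence for a dense set of
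cubes $(h,a)$ in $V^d$, the affine map
$y\mapsto\partial_a\Phi(h)y+\partial_a\kappa(h)$ vanishes on a dense set, and
$\partial_a\Phi(h)$ has small rank.

By $\mathrm R(d)$, there is $\Psi$ of degree at most $d$ such that
$\Phi(h)-\Psi(h)$ has small rank for a dense set of $h$. For each such $h$,
pigeonhole the value of $(\Phi(h)-\Psi(h))y$ on the fibre. Then
$\xi(h,y)\sim\Psi(h)y$ on a dense set. A polynomial map of degree at most $d+1$
on $V^{d+1}$ is the sum of a multilinear map and a cylindrical one, so
$\mathrm M(d)$ follows.

\emph{Proof of $\mathrm P(d+1)$.} By box counting,
$\partial_a\partial_hv(y)=0$ for a dense set of
$(y,a,h)\in V\times V\times V^{d+1}$. So for a dense set of $h$ there is
$\xi(h)$ such that $\partial_hv(y)=\xi(h)$ for a dense set of $y$. If all the
variables of $h$ but $h_l$ are fixed, this equation has the form
$g(y+h_l)-g(y)=\xi(h_l)$. When $h_l$ ranges over any dense subset of the fibre,
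counting $4$-cycles among the pairs $(y,y+h_l)$ shows that $\xi$ satisfies the
hypothesis of Theorem~\ref{thm:freiman} there. Applying that theorem in each
direction in turn, we may assume that $\xi$ is separately affine. By
$\mathrm M(d)$, after fixing $y$ we have $v(y+\Sigma h)\sim T(h)$ on a dense
set, with $T$ multilinear. Apply Proposition~\ref{prop:integrate} with
$\theta=T$, $\theta'=1$ and $D=d+1$, and then $\mathrm P(d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
It suffices to show, by induction on $j\leq s$, that if $\|f\|_{U^{j+1}}$ is
noticeable, then so is $\E f\,e(-R)$ for some $R$ of degree at most $j$.
The case $j=1$ is Fourier analysis.

Let $j\geq2$. For a dense set of $h\in V^{j-1}$ there is $\xi(h)\in V^*$ with
$\widehat{\Delta_hf}(\xi(h))$ noticeable. By \cite[Proposition~6.1]{Gow01},
whose proof is valid in any finite abelian group, $\xi$ satisfies the
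hypothesis of Theorem~\ref{thm:freiman} on every dense subset of a fibre.
So we may assume that $\xi$ is separately affine. By $\mathrm M(j-2)$ it agrees
on a dense set with $T+\xi'$, where $T$ is multilinear and $\xi'$ is
cylindrical. Hence
\[
 \E_h\bigl|\widehat{\Delta_hf}(T(h)+\xi'(h))\bigr|^2
 =\E_{y,a,h}\Delta_a\Delta_hf(y)\,e\bigl(-(T(h)+\xi'(h))\cdot a\bigr)
\]
is noticeable. Fixing $y$ and translating $f$, we obtain a noticeable average
$\E_xf(\Sigma x)e(Q(x))\prod_lb_l(x)$ over $V^j$, with $Q$ multilinear and
$b_l$ as in Lemma~\ref{lem:symmetry}.

By that lemma and Theorem~\ref{thm:rank}, permuting the arguments of $Q$
changes it by a form of low rank. So if $R_0(y)=Q(y,\ldots,y)/j!$, then
$Q(x)-R_0(\Sigma x)$ is the sum of a cylindrical function and a form of low
rank. Splitting the average according to the values of the factors of this
form, we may replace $Q(x)$ by $R_0(\Sigma x)$, with new functions $b_l$.
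By \eqref{eq:CS}, $\|f\,e(R_0)\|_{U^j}$ is noticeable, and the induction
hypothesis applies.
\end{proof}

\section{From local to global polynomials}\label{sec:global}

Twice we shall meet a family of varieties that depend on a parameter in an
arbitrary way. The next proposition makes the dependence structured, without
changing the number of equations or their degrees. A qualitative result of
this kind for random subspaces is due to Hatami and Lovett \cite{HL13}.

Let $\Omega$ be a finite probability space, $U$ a vector space, and $j\leq s$.
Let $\mathcal F$ be a class of families $(F_\phi)_{\phi\in\Omega}$ of bounded
functions on $U$. For $1\leq i\leq j$, let $\mathcal P_i$ be a class of
families $(R_\phi)_{\phi\in\Omega}$ of polynomials on $U$ of degree at most
$i$; we give them \emph{weight} $i$. Assume that $Fe(cR)\in\mathcal F$ whenever
$F\in\mathcal F$, $R\in\mathcal P_i$ and $c\in\F_p$. Assume also:
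\begin{itemize}
\item[(H)] Let $F\in\mathcal F$. Suppose that for $\phi$ in a dense set there
is a polynomial $Q_\phi$ of degree at most $i$ with $\E_UF_\phi\,e(Q_\phi)$
noticeable. Then there is $R\in\mathcal P_i$ such that $\E_Ue(Q_\phi-R_\phi)$
is noticeable for $\phi$ in a dense subset.
\end{itemize}

\begin{proposition}\label{prop:global}
Let $F\in\mathcal F$ be real, and let $(d_1,\ldots,d_m)$ be a type of small
length with all $d_a\leq j$. Suppose that for a dense set of $\phi$ there is a
system $S_\phi$ of this type with $\E_UF_\phi1_{Z(S_\phi)}\geq e^{-L}$.
Then there are a tuple $R$ of a small number of members of the $\mathcal P_i$,
and polynomials $\Gamma_a$ of weighted degree at most $d_a$, such that
\[ \E_UF_\phi\,1[\Gamma(R_\phi)=0]\geq2^{-j}e^{-L} \]
for a dense set of $\phi$.
\end{proposition}

The proof uses (H) only with bounds $L^{O(1)}$ and $\exp(-L^{O(1)})$, where the
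exponents depend on $k$ and on the exponent in the conclusion of (H).

\begin{proof}
We show by descending induction on $i$ that
\begin{equation}\label{eq:stage}
 \E_UF_\phi\,1[\Gamma(R_\phi,Q_\phi)=0]\geq2^{i-j}e^{-L}
\end{equation}
on a dense set $\Omega_i$. Here $R$ and $\Gamma$ are independent of $\phi$, and
$\Gamma_a$ has weighted degree at most $d_a$. The tuple $Q_\phi$ has small
length, and each of its entries has a fixed weight, at most $i$, which bounds
its degree. For $i=j$ take $Q_\phi=S_\phi$. For $i=0$ the entries of $Q_\phi$
are constants, and pigeonholing them ends the proof.

Assume \eqref{eq:stage} for some $i\geq1$, and let $t$ be the number of
variables of $\Gamma$. Expand
$1[\Gamma(r,q)=0]=\sum_{\mu,\lambda}c_{\mu,\lambda}e(\mu\cdot r+\lambda\cdot q)$,
where $|c_{\mu,\lambda}|\leq1$. Call $\lambda$ \emph{relevant} to $\phi$ if for
some $\mu$ we have
\[
 |\E_UF_\phi\,e(\mu\cdot R_\phi+\lambda\cdot Q_\phi)|
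 \geq\eta:=p^{-t}2^{-j}e^{-L}.
\]
For each $(\mu,\lambda)$, apply (H) repeatedly until the set of
$\phi\in\Omega_i$ still to be treated has measure below $p^{-t}/2$ times that
of $\Omega_i$. We obtain a list of $\exp(L^{O(1)})$ members of $\mathcal P_i$
with the following property. For at least half of $\Omega_i$, and every
relevant $\lambda$, there is $R'$ in the list with
$\E_Ue(\lambda\cdot Q_\phi-R'_\phi)$ noticeable.

Let $Q'$ be the part of $Q$ of weight $i$, and $\lambda'$ the corresponding
part of $\lambda$. Among the $\lambda'$ with $\lambda$ relevant, choose a basis
of their span. Pigeonhole this basis and the associated members of the list.
After a linear change of the entries of $Q'$, the basis consists of the first
$m'$ standard vectors. For $a\leq m'$, \eqref{eq:polyrank} gives
\begin{equation}\label{eq:subst}
 Q'_{a,\phi}=R'_{a,\phi}+P_{a,\phi}+\sum_bA_{ab,\phi}B_{ab,\phi}.
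\end{equation}
Here $R'_a\in\mathcal P_i$, the other polynomials have degree less than $i$,
and each product has degree at most $i$. Pigeonhole the number of products and
the degrees.

Next, replace the entries $Q'_{a,\phi}$ with $a>m'$ by independent uniformly
random constants. In expectation, this deletes from the Fourier expansion the
terms with $\lambda'_a\neq0$ for some $a>m'$, and leaves the others unchanged.
The deleted terms are not relevant. So for each $\phi$, some choice of
constants decreases \eqref{eq:stage} by at most
$p^t\eta\leq2^{i-1-j}e^{-L}$. Regard these constants as entries of weight $0$,
and substitute \eqref{eq:subst} into $\Gamma$. The weighted degrees do not
increase, and we have \eqref{eq:stage} for $i-1$.
\end{proof}

In both applications we verify (H) by passing to a dual function, as in
\cite{PP24}.

\section{Counting progressions}\label{sec:count}

For $f\geq0$, let $\|f\|_{j,m}$ be the largest average of $f$ on a nonempty
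set defined by at most $m$ polynomial equations of degree at most $j$.
In particular $\|f\|_{0,m}=\E f$. The aim of this section is the following.

\begin{proposition}\label{prop:count}
There are $\eps,C>0$ such that, if $f\colon V\to[0,e^L]$ satisfies $\E f=1$ and
$\|f\|_{s,L^C}\leq1+\eps$, then
\[ \E_{x,y}f(x)f(x+y)\cdots f(x+(k-1)y)\geq\tfrac12. \]
\end{proposition}

\subsection{Comparison of shifted products}

Fix $\eps\in(0,1)$, to be chosen in terms of $k$. The exponents in
``small'' and ``noticeable'' may depend on it. The decomposition into
simultaneously spread pieces in the next proof is similar to one in
\cite{JLLOS25}.

\begin{lemma}\label{lem:linear}
Let $f,g\colon V\to[0,1]$ and $F=f-(1+\eps)g$. Suppose that
$\E_{x,y}F(x+y)1_{B_1}(x)1_{B_2}(y)\geq e^{-L}$. Then $\E_Zf>\E_Zg$ for some
affine subspace $Z$ of small codimension.
\end{lemma}

\begin{proof}
A \emph{cell} is a product of two sets lying in cosets of one subspace.
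Its \emph{density} is the smaller of the two relative densities, and its
\emph{mean} is the average of $F(x+y)$ on it. The cell $B_1\times B_2$ has
density and mean at least $e^{-L}$. Put $\eta=e^{-L}/100$. We describe a step
that either ends the proof, or doubles the mean while multiplying the density
by at least $\eta^2$ and adding a small amount to the codimension. As $F\leq1$,
there are $O(L)$ steps. So all densities are at least $e^{-K}$ with $K=O(L^2)$.
Take an even $r$ close to $10K$, and let $\eps_1$ and $q$ be the spreadness
parameters given by Theorem~\ref{thm:KM} for $\eps/8$, with $r$ in place of
$L$.

By repeated density increments, a set of density $\beta$ can be \emph{peeled}.
This means that, apart from a proportion $\eta$ of its points, it is
partitioned into pieces, each of which has density at least $\eta\beta$ and is
$(\eps_1,q)$-spread in an affine subspace of codimension at most
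$q'=O(qK/\eps_1)$.

Consider a cell $B_1\times B_2$ of density $\beta$ and mean $\tau\geq e^{-L}$.
Peel $B_1$ with the stronger parameters $(\eps_1/100,q+q')$. For each piece
$B_1'$, of density $\beta'$ in a coset of $U'$, cut $B_2$ along the cosets of
$U'$. Discard the parts of density below $\eta\beta$, and peel the others with
parameters $(\eps_1,q)$. For each resulting piece, in a coset of $U''$, cut
$B_1'$ along the cosets of $U''$ and discard the parts of density below
$\eta\beta'$. This partitions all but a proportion $4\eta$ of the cell into
cells of density at least $\eta^2\beta$.

Call a new cell \emph{good} if its first factor has density at least
$(1-\eps_1/3)\beta'$. Then both factors are $(\eps_1,q)$-spread. Since $B_1'$
has density at most $(1+\eps_1/100)\beta'$ on every coset of $U''$, the cells
that are not good make up a proportion at most $1/4$.

On a good cell, let $\nu$ be the density of $x+y$ on the coset $Z$ that
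contains it. Then $\nu\leq e^K$, and by Theorem~\ref{thm:KM} we have
$|\nu-1|\leq\eps/4$ outside a proportion $2^{-r}$ of $Z$. So the mean is at
most
\[ (1+\eps/4)(\E_Zf-\E_Zg)+\eta. \]
If $\E_Zf>\E_Zg$ for some good cell, we are done. Otherwise the cells that are
not good contribute at least $\tau-5\eta\geq\tau/2$, and one of them has mean
at least $2\tau$.
\end{proof}

The next lemma is the analogue in $\F_p^n$ of the shift comparison in
\cite{OAI26}.

\begin{lemma}\label{lem:shift}
There is $C$ such that the following holds. Let $1\leq j\leq s$ and
$f,g\colon V\to[0,e^L]$. For all $h$ outside a set of density $e^{-L}$,
\[
 \|f(\cdot+h)g\|_{j-1,L}\leq(1+\eps)\|f\|_{j,L^C}\|g\|_{j-1,L}+e^{-L}.
\]
\end{lemma}

\begin{proof}
Suppose not, and put $\gamma=\|f\|_{j,L^C}\leq e^L$ and $F=f-(1+\eps)\gamma$.
By Theorem~\ref{thm:warning}, for a proportion at least $e^{-L}$ of the $h$
there is a set $Z_h$, defined by at most $L$ equations of degree at most $j-1$,
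with
\begin{equation}\label{eq:shift}
 \E_xF(x+h)g(x)1_{Z_h}(x)\geq e^{-L}p^{-sL}.
\end{equation}
If $j\geq2$, we rescale $F$ and $g$ and apply Proposition~\ref{prop:global}
with $\Omega=U=V$. Let $\mathcal F$ consist of the families $F_1(x+h)F_2(x)$
with $F_1,F_2$ bounded. For $i\leq j-1$, let $\mathcal P_i$ consist of the
families $R(x+h)+R'(x)$ that have degree at most $i$ in $x$, where
$\deg R,\deg R'\leq i+1$.

We check (H). Choose $c_h$ of modulus $1$ on the given dense set, and zero
elsewhere, so that $\E_{h,x}c_hF_1(x+h)F_2(x)e(Q_h(x))$ is noticeable.
This equals $\E F_1H$, where $H(y)=\E_hc_hF_2(y-h)e(Q_h(y-h))$. Hence
\begin{align*}
 \E|H|^2&=\E_hc_h\E_x\overline{H(x+h)}F_2(x)e(Q_h(x))\\
 &\leq\E_h\|\overline{H(\cdot+h)}F_2\|_{U^{i+1}}\leq\|H\|_{U^{i+2}}
\end{align*}
is noticeable; the last step is the Gowers--Cauchy--Schwarz inequality.
By Theorem~\ref{thm:inverse} there is $R$ of degree at most $i+1$ such that
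\[ \E H\,e(-R)=\E_xF_2(x)\,\E_hc_he(Q_h(x)-R(x+h)) \]
is noticeable. By Cauchy--Schwarz in $x$, there is $h_0$ such that
$\E_xe(Q_h(x)-R(x+h)-R'(x))$ is noticeable for a dense set of $h$ with
$c_h\neq0$, where $R'(x)=Q_{h_0}(x)-R(x+h_0)$. This proves (H).

So, with a noticeable lower bound in \eqref{eq:shift} for a dense set of $h$,
we may assume that membership of $Z_h$ is determined by $R(x+h)$ and $R'(x)$.
Here $R$ and $R'$ are fixed tuples of a small number of polynomials of degree
at most $j$. For $j=1$ this holds trivially. Pigeonhole the values of
$R(x+h)$ and $R'(x)$, and write $g$ as an average of multiples of indicator
functions. We obtain a level set $Y$ of $R$ and sets $B_1,B_2$ such that
$\E_{x,h}(F1_Y)(x+h)1_{B_1}(x)1_{B_2}(h)$ is positive and noticeable.
Lemma~\ref{lem:linear}, applied to $e^{-L}f1_Y$ and $e^{-L}\gamma1_Y$, gives an
affine subspace $Z$ of small codimension with $\E_{Y\cap Z}f>\gamma$.
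None of these bounds depends on $C$, so for large $C$ this contradicts the
definition of $\gamma$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:count}}

In this subsection the constants in $O(\eps)$ are independent of $\eps$.
Let $r$ be the least even integer with $r\geq L/\eps$. Take independent
uniformly random $x_{l,i}\in V$, for $l\in[s]$ and $i\in[r]$.
For $0\leq t\leq s$ and $I\subseteq[r]^t$, put
\[
 f_I(y)=\prod_{(i_1,\ldots,i_t)\in I}f(y+x_{1,i_1}+\cdots+x_{t,i_t}).
\]
We claim that for any small $K$, if $C$ is large enough, then
\[ \|f_I\|_{s-t,K}\leq\gamma_t:=\exp\bigl(2\eps(t+1)r^t\bigr) \]
with probability at least $1-e^{-K}$. For $t=0$ this is the hypothesis.
For $t\geq1$ we have $f_I=\prod_{i\leq r}f_{I_i}(\cdot+x_{t,i})$, where
$I_i\subseteq[r]^{t-1}$. Apply the induction hypothesis to all the $f_{I_i}$,
with a larger small value of $K$. Then multiply in the $r$ factors one at a
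time, using Lemma~\ref{lem:shift} with a sufficiently large small parameter.
Each factor multiplies the bound by at most $(1+2\eps)\gamma_{t-1}$, and the
claim follows. Since $f_I\leq e^{Lr^s}$, taking $K=2Lr^s$ gives
\begin{equation}\label{eq:grid}
 \E\bigl(\E_yf_I(y)\bigr)^2\leq e^{O(\eps r^t)}\qquad(I\subseteq[r]^t).
\end{equation}

It remains to turn these upper bounds into a lower bound.
For $x\in V^k$ let $\psi_l(x)=\sum_i(l-i)x_i$. Then $(\psi_1,\ldots,\psi_k)$ is
a uniformly random progression, and $\psi_l$ involves every variable except
$x_l$. Put $\Lambda_J=\E\prod_{l\in J}f(\psi_l)$. We show by induction on $|J|$
that $\Lambda_J\geq1-O(\eps)$, which proves the proposition. This is clear for
$|J|\leq1$. Otherwise, relabel the forms and the variables so that
$J=J'\cup\{k-1,k\}$ with $J'\subseteq[s]$. Let
\[
 g(y)=\frac12\begin{pmatrix}\sqrt3\\ f(y)\end{pmatrix},\qquad
 M=\frac12\begin{pmatrix}1&\sqrt3\\ \sqrt3&-1\end{pmatrix},\qquad
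 G(x)=\langle g(\psi_{k-1}),Mg(\psi_k)\rangle.
\]
The matrix $M$ is orthogonal, and
$8G=3+3f(\psi_{k-1})+3f(\psi_k)-f(\psi_{k-1})f(\psi_k)$. Let $f_l=f(\psi_l)$
for $l\in J'$, and $f_l=1$ for the other $l\in[s]$. Then
$N_0:=\E\,G\prod_{l\leq s}f_l$ satisfies
\[
 8N_0=3\bigl(\Lambda_{J'}+\Lambda_{J'\cup\{k-1\}}+\Lambda_{J'\cup\{k\}}\bigr)
 -\Lambda_J.
\]
By the induction hypothesis, it is enough to prove that $N_0\leq1+O(\eps)$.

For $t\leq s$ let
\[
 N_t=\E\prod_{(i_1,\ldots,i_t)\in[r]^t}\Bigl(G\prod_{t<l\leq s}f_l\Bigr)
 (x_{1,i_1},\ldots,x_{t,i_t},x_{t+1},\ldots,x_k).
\]
In $N_{t-1}$, the product $w\geq0$ of the $r^{t-1}$ copies of $f_t$ is
independent of $x_t$. H\"older's inequality gives
$|N_{t-1}|^r\leq(\E w)^{r-1}\|w\|_\infty N_t$. After rescaling the variables,
\eqref{eq:grid} gives $\E w\leq e^{O(\eps r^{t-1})}$. Also
$\|w\|_\infty\leq e^{Lr^{t-1}}\leq e^{\eps r^t}$. Therefore
$|N_0|\leq e^{O(\eps)}N_s^{1/r^s}$.

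Finally, we have $N_s=\E\langle G_1,M^{\otimes r^s}G_2\rangle$. Here $G_1$ is
the average over $x_k$ of the tensor product of the $r^s$ copies of
$g(\psi_{k-1})$, and $G_2$ is defined symmetrically. The coordinates of these
tensors are indexed by the sets $I\subseteq[r]^s$. After rescaling the
variables,
\[
 \E\|G_1\|^2=\E\|G_2\|^2
 =\sum_I(3/4)^{r^s-|I|}(1/4)^{|I|}\,\E\bigl(\E_yf_I(y)\bigr)^2
 \leq e^{O(\eps r^s)}.
\]
As $M$ is orthogonal, Cauchy--Schwarz gives $N_s\leq e^{O(\eps r^s)}$, as
required. \qed

\section{Vector spaces}\label{sec:vector}

\subsection{Random subspaces of a variety}

Let $t$ be sufficiently large in terms of $k$, and let $P$ be a system on $V$
of type $(j,\ldots,j)$ and length $m\leq t$. We call $P$ \emph{$t$-regular} if
\[
 \bias\bigl(\partial^j(\lambda\cdot P)\bigr)\leq p^{-t^{s+2}}
 \qquad\text{for all }\lambda\neq0.
\]
Put $Y=Z(P)$ and $U=\F_p^t$. Let $\Omega$ be the set of affine maps
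$\phi\colon U\to V$ with image in $Y$, with the uniform measure.

\begin{lemma}\label{lem:sample}
Let $P$ be $t$-regular, and let $F$ be bounded and supported on $Y$.
\begin{enumerate}
\item[(a)] The density of $\Omega$ among all affine maps is at least
$p^{-t^{s+2}}$.
\item[(b)] For $1\leq i\leq s+1$ we have
$\E_\Omega\|F\circ\phi\|_{U^i}^{2^i}\leq
2p^{m2^i}\|F\|_{U^i}^{2^i}+O(p^{s+1-t})$.
\item[(c)] We have $\E_\Omega|\E_U(F\circ\phi)-\E_YF|^2\ll p^{s+1-t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N\leq(t+1)^s$ be the dimension of the space of polynomials of degree at
most $j$ on $U$. We have
$1_\Omega(\phi)=\E_\lambda e\bigl(\sum_a\lambda_a(P_a\circ\phi)\bigr)$, where
$\lambda$ ranges over the $m$-tuples of linear functionals on this space.

Let $B$ be either the empty set or the cube
$\{0,1\}^i\times\{0\}^{t-i}\subseteq U$, and let $\Pi(\phi)$ be a product of
bounded functions of the points $\phi(u)$, $u\in B$. The polynomials of degree
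at most $j$ that vanish on $B$ are spanned by products $\ell_1\cdots\ell_j$ of
affine functions, possibly constant, that vanish on $B$. For the cube, take the
monomial multiples of $u_l(u_l-1)$ for $l\leq i$ and of $u_l$ for $l>i$.
Suppose that some $\lambda_a$ is not a combination of evaluations at points of
$B$. Then there is such a product with
$\mu:=(\lambda_a(\ell_1\cdots\ell_j))_a\neq0$. Apply \eqref{eq:CS} on the space
of all affine maps, with $H_r=\{u\mapsto\ell_r(u)h:h\in V\}$ for $r\in[j]$.
Each $\phi(u)$ with $u\in B$ is invariant under some $H_r$, so
\[
 \Bigl|\E_\phi\Pi(\phi)\,e\Bigl(\sum_a\lambda_a(P_a\circ\phi)\Bigr)\Bigr|
 \leq\bias\bigl(\partial^j(\mu\cdot P)\bigr)^{1/2^j}\leq p^{-mN-t}.
\]
Taking $B=\emptyset$ shows that $\Omega$ has density at least $p^{-mN}/2$,
which gives (a).

For (b), note that $\Omega$ is invariant under the affine automorphisms of $U$,
and that all but a proportion $O(p^{s+1-t})$ of the $i$-dimensional cubes in
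$U$ are equivalent to $B$. So it suffices to bound $\E_\Omega\Pi$, where $\Pi$
is the product in the definition of $\|F\|_{U^i}$, taken over $\phi(B)$.
At most $p^{m2^i}$ tuples $\lambda$ are not covered by the estimate above.
For each of them the phase is $1$ on the support of $\Pi$, so the average over
all $\phi$ is $\|F\|_{U^i}^{2^i}$. Dividing by the density of $\Omega$ gives
(b). For (c), apply (b) with $i=1$ to $\frac12(F-\E_YF)1_Y$.
\end{proof}

\begin{proposition}\label{prop:lift}
There is $C$ such that the following holds if $P$ is $t$-regular, $m\leq L$ and
$t\geq L^C$. Let $F\colon V\to[-1,1]$, and fix a type of length at most $L$.
Suppose that for a proportion at least $e^{-L}$ of the $\phi\in\Omega$ there is
a system $S_\phi$ of this type on $U$ with
$\E_U(F\circ\phi)1_{Z(S_\phi)}\geq e^{-L}$. Then there is a system $S$ of the
same type on $V$ with $\E_YF1_{Z(S)}>0$.
\end{proposition}

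\begin{proof}
Apply Proposition~\ref{prop:global}, where $\mathcal F$ consists of the
families $F_1\circ\phi$ with $F_1$ bounded, and $\mathcal P_i$ of the families
$R\circ\phi$ with $\deg R\leq i\leq s$. If $C$ is large, the error terms in
Lemma~\ref{lem:sample} are negligible compared with all the noticeable
quantities that occur.

To check (H), choose $c_\phi$ of modulus $1$ on the given dense set, and zero
elsewhere, so that $\E_{\phi,u}c_\phi F_1(\phi(u))e(Q_\phi(u))$ is noticeable.
Let $H(y)$ be the conditional expectation of $c_\phi e(Q_\phi(u))$ given
$\phi(u)=y$, and put $H(y)=0$ if this event is empty. Then $H$ is bounded and
supported on $Y$, and $\E_{\phi,u}(F_1H)(\phi(u))$ is noticeable. Hence so is
\[
 \E_{\phi,u}|H(\phi(u))|^2
 =\E_\phi c_\phi\E_u\overline{H(\phi(u))}e(Q_\phi(u))
 \leq\E_\phi\|H\circ\phi\|_{U^{i+1}}.
\]
By Lemma~\ref{lem:sample}(b) and Theorem~\ref{thm:inverse}, $\E_YH\,e(-R)$ is
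noticeable for some $R$ of degree at most $i$. By Lemma~\ref{lem:sample}(c), so
is
\[ \E_{\phi,u}(H\,e(-R))(\phi(u))=\E_\phi c_\phi\E_Ue(Q_\phi-R\circ\phi). \]
This proves (H).

We obtain a system $S=\Gamma(R)$ of the required type such that
$\E_U(F1_{Z(S)})\circ\phi\geq2^{-s}e^{-L}$ for a dense set of $\phi$.
Lemma~\ref{lem:sample}(c) now gives $\E_YF1_{Z(S)}>0$.
\end{proof}

\subsection{An extremal variety}

We choose a variety on which the given set is as dense as possible, with a
penalty for each equation that grows quickly with the degree. Extremality makes
each layer of equations regular relative to the lower ones, in the spirit of
the relative rank of Lampert and Ziegler \cite{LZ24}.

\begin{proof}[Proof of Theorem~\ref{thm:vector}]
We have $\rho_k(\F_2^n)=2^{-n}$, and $\rho_k(\F_p^n)=\rho_p(\F_p^n)$ for
$3\leq p<k$. So we may assume that $p\geq k$. Let $X\subseteq\F_p^n$ be
$k$-progression-free of density $\delta$. Choose integer constants
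$C_0,C_1,C_2$, each sufficiently large in terms of $k$ and the preceding ones,
and put
\[
 L=\lceil\log(2^sp/\delta)\rceil+1,\qquad
 M_s=L^{C_0},\qquad M_{j-1}=M_j^{C_2}\quad(1\leq j\leq s).
\]
It suffices to prove that $n<M_0$, since $M_0=L^{O(1)}$. Suppose that
$n\geq M_0$.

The \emph{cost} of a system $S$ of type $(d_1,\ldots,d_m)$ is
$w(S)=\sum_aM_{d_a}^{-2}$. Given a subset of the ambient space and a system
with $Z(S)\neq\emptyset$, let $\val(S)$ be $e^{-w(S)}$ times the density of the
subset on $Z(S)$. For $j=0,\ldots,s$ we construct a space $V_j$ of dimension at
least $M_j$, a $k$-progression-free set $X_j\subseteq V_j$, and a system $S_j$
on $V_j$ all of whose type entries exceed $j$, such that
\begin{enumerate}
\item[(a)] $\val(S_j)\geq2^{-j}\delta$;
\item[(b)] $\val(S)\leq e^{1/M_j}\val(S_j)$ for every system $S$ on $V_j$ of
length at most $M_j$.
\end{enumerate}
For $j=0$ take $V_0=\F_p^n$ and $X_0=X$, and let $S_0$ maximize $\val$ among
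the systems of length at most $M_0$.

Suppose that stage $j-1$ is complete, and put $M=M_j$ and $t=M^{C_1}$. Write
$S_{j-1}=(P,S')$, where $P$ consists of the equations with type entry $j$.
Let $\beta$ be the density of $X_{j-1}$ on $Z(S_{j-1})$. By (a) we have
$\beta e^{-w(S_{j-1})}\geq e^{-L}$. In particular $w(S_{j-1})\leq L$, so
$S_{j-1}$ has length at most $LM^2\leq M^3$.

\emph{The system $P$ is $t$-regular.} Otherwise, by \eqref{eq:polyrank}, some
nontrivial combination $\lambda\cdot P$ is a function of $t^{O(1)}$ polynomials
of degree less than $j$. For $j=1$ it is constant, and no such polynomials are
needed. Choose a level set of these polynomials on whose intersection with
$Z(S_{j-1})$ the set $X_{j-1}$ has density at least $\beta$. On this level set
$\lambda\cdot P$ vanishes, so one equation of $P$ is redundant. The
intersection is therefore defined by a system of length at most $M_{j-1}$ and
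cost at most
\[ w(S_{j-1})-M^{-2}+t^{O(1)}M_{j-1}^{-2}<w(S_{j-1})-1/M_{j-1}. \]
This contradicts (b).

\emph{The next stage.} Let $Y=Z(P)$, choose $\phi\in\Omega$ at random, and put
\[ V_j=\F_p^t,\qquad X_j=\phi^{-1}(X_{j-1}),\qquad S_j=S'\circ\phi. \]
By Lemma~\ref{lem:sample}(a), $\phi$ fails to be injective with probability at
most $p^{t^{s+2}+t-M_{j-1}}<1/10$. If it is injective, then $X_j$ is
$k$-progression-free. By Theorem~\ref{thm:warning}, the function
$(1_{X_{j-1}}-e^{-1/(3M)}\beta)1_{Z(S')}$ has average at least
$\exp(-M^{O(1)})$ on $Y$. So by Lemma~\ref{lem:sample}(c), with probability at
least $9/10$ we have $Z(S_j)\neq\emptyset$ and
\[ \val(S_j)\geq e^{-1/(3M)}\beta e^{-w(S')}, \]
which gives (a).

Suppose that (b) fails for all the $\phi$ with these two properties. Each of
them has a system $S_\phi$ of length at most $M$ with
$\val(S_\phi)>e^{2/(3M)}\beta e^{-w(S')}$. For a proportion at least
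$\frac12(s+1)^{-M}$ of $\Omega$, these systems have a common type. Let $w_0$ be
its cost, and put $\gamma=\beta\exp(w_0-w(S')+1/(3M))$. The density of
$\phi^{-1}(X_{j-1})$ on $Z(S_\phi)$ exceeds $e^{1/(3M)}\gamma$. Hence
$e^{-L}\leq\gamma<1$, and Theorem~\ref{thm:warning} gives
\[
 \E_U\bigl((1_{X_{j-1}}-\gamma)\circ\phi\bigr)1_{Z(S_\phi)}
 \geq\frac{\gamma\,p^{-sM}}{3M}.
\]
Apply Proposition~\ref{prop:lift} with $M^4$ in place of $L$. It gives a system
$S$ on $V_{j-1}$, of the same type as the $S_\phi$, such that $X_{j-1}$ has
density greater than $\gamma$ on $Z(P,S)$. Then
\[ \val(P,S)>\gamma e^{-w_0-w(P)}=e^{1/(3M)}\val(S_{j-1}), \]
contradicting (b) at stage $j-1$. So some $\phi$ completes stage $j$.

\emph{Conclusion.} The system $S_s$ is empty, so $X_s$ has density
$\delta_s\geq e^{-L}$ in $V_s$. A system of length at most $M_s$ has cost at
most $1/M_s$. By (b), the function $f=1_{X_s}/\delta_s$ satisfies
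$\|f\|_{s,M_s}\leq e^{2/M_s}$, and so Proposition~\ref{prop:count} applies.
Since $X_s$ contains only trivial progressions, we obtain
\[ \tfrac12\leq\delta_s^{1-k}|V_s|^{-1}\leq e^{kL}p^{-M_s}, \]
which is false for large $C_0$.
\end{proof}

\section{Arbitrary groups}\label{sec:groups}

\subsection{From intervals to finite groups}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c$ and $\alpha\leq1$ be as in Theorem~\ref{thm:vector}, and put
$\gamma=\alpha/10$. We may assume that $|G|$ is large.

Suppose that $G$ has an element of order $m\geq N$. Choosing representatives
gives $\rho_k(C_m)\leq\rho_k(m)$. Covering $[m]$ by at most $2m/N$ intervals of
length $N$ gives $\rho_k(m)\leq2\rho_k(N)$. By Lemma~\ref{lem:coset},
$\rho_k(G)\leq2\rho_k(N)$.

Suppose now that there is no such element. Let $A$ be the abelian subgroup of
Theorem~\ref{thm:pyber}, and put $\ell=\log|A|$. Then
$\log N\leq\ell^{\alpha/4}$. If $A$ has $n$ invariant factors, then
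$|A|\leq N^n$, so $n\geq\ell^{1/2}$. Moreover $A$ contains $\F_p^n$ for some
prime $p<N$. Lemma~\ref{lem:coset} and Theorem~\ref{thm:vector} give
\[
 \rho_k(G)\leq N\exp(-c\,\ell^{\alpha/2})\leq\frac1N\leq\rho_k(N).\qedhere
\]
\end{proof}

Corollary~\ref{cor:main} follows, with $\alpha'=\alpha\gamma$ for the exponent
$\alpha$ in \eqref{eq:interval}.

\subsection{Sets of small doubling}

The uniform bound also applies to finite sets in an arbitrary abelian group,
whatever its torsion.

\begin{corollary}
Fix $k\geq3$ and assume \eqref{eq:interval}. There is $\alpha''>0$ such that
every finite $k$-progression-free subset $X$ of an abelian group satisfies
\[ |X+X|\gg|X|\exp\bigl((\log|X|)^{\alpha''}\bigr). \]
\end{corollary}

\begin{proof}
Let $K=|X+X|/|X|$ and $\ell=\log(3K)$. By \cite[Theorem~1.1]{San12}, the set
$2X-2X$ contains a proper coset progression $H+P$ of rank at most $\ell^{O(1)}$
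and size at least $\exp(-\ell^{O(1)})|X|$. Since $|3X-2X|\leq K^5|X|$, the set
$X$ has density at least $K^{-5}$ on some translate of $H+P$. Partition this
translate into cosets of $H$, or into progressions along the longest side of
$P$, whichever gives the larger pieces. Their size $m$ satisfies
$\log m\geq\ell^{-O(1)}\log|H+P|$, and $X$ has density at least $K^{-5}$ on one
of them. Corollary~\ref{cor:main} or \eqref{eq:interval} gives
$\log m\leq\ell^{O(1)}$. Hence $\log|X|\leq\ell^{O(1)}$.
\end{proof}

It remains open whether, for $k\geq4$, one has $\rho_k(\F_p^n)\ll e^{-cn}$
uniformly in $p$. By the argument of \cite[Proposition~5.1]{Sab26}, this would
give \eqref{eq:conj} for all finite abelian groups.

\end{document}
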